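\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{definition}[equation]{Definition}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{remark}[equation]{Remark}

\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\n}{\nabla}
\newcommand{\h}{\mathbf H}
\newcommand{\N}{\mathbf n}
\newcommand{\bd}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}

\title{Stable orientable self-shrinkers in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, in every dimension, the plane and the round sphere are the only $F$-stable orientable shrinkers of codimension two. Non-orientability is therefore necessary for an exotic stable shrinker such as the M\"obius shrinker in $\R^4$. The proof relates the second variation of the Gaussian area to a Dirac operator, whose index produces a parallel normal field. As an application, round spheres uniquely minimize entropy among closed orientable surfaces of any genus in $\R^4$.
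\end{abstract}
\maketitle

\section{\bf Introduction}
\label{sec:intro}

Singularities of mean curvature flow are modeled on shrinkers, the submanifolds satisfying $\h=-x^\perp/2$. There are far too many shrinkers to list, but only the stable ones are expected to survive a perturbation of the flow. For hypersurfaces, Colding--Minicozzi \cite{CM12} determined them. The plane and the round sphere are the only $F$-stable embedded shrinkers, and the entropy of an embedded shrinker can be lowered unless it is a generalized cylinder. This classification is the starting point of the theory of generic mean curvature flow.

The same statement is false in codimension two. Braxton--Lee--Zhu \cite{BLZ26} recently proved that a shrinking M\"obius bundle in $\R^4$, constructed by Lee--Wang \cite{LW09}, is $F$-stable. Their theorem raises the question of which other stable singularities appear once a second normal direction is available. Our main result is that no orientable ones do.

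Throughout, shrinkers are smooth, connected, properly immersed, and without boundary. A \emph{generalized cylinder} is a rotation of the standard embedding of $\Sp^k(\sqrt{2k})\times\R^{n-k}$ in $\R^{n+1}\subset\R^{n+2}$, where $k=0$ stands for the plane.

\begin{thm}
\label{thm:main}
An orientable shrinker $\Sigma^n$ in $\R^{n+2}$ is $F$-stable if and only if it is a plane or a round sphere $\Sp^n(\sqrt{2n})$.
\end{thm}

Nothing is assumed about compactness, embeddedness, curvature, symmetry, or the normal connection. By \cite{BLZ26}, orientability cannot be dropped. The classification extends to stability for the entropy $\lambda$.

\begin{thm}
\label{thm:entropy-stable}
Let $\Sigma^n$ be an orientable shrinker in $\R^{n+2}$ that is not a generalized cylinder, and write $\Sigma=\Sigma'\times\R^m$ with $m\ge0$ maximal. Then there is a compactly supported variation $\Sigma'_s$ of $\Sigma'$ such that $\lambda(\Sigma'_s\times\R^m)<\lambda(\Sigma)$ for all small $s\neq0$.
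\end{thm}

Since entropy does not increase along the flow, the perturbed submanifolds can never develop a singularity modeled on $\Sigma$. In this sense, which is that of \cite{CM12}, the only generic smooth orientable singularity models in codimension two are spheres and cylinders.

Earlier classifications in higher codimension require additional structure. The second variation theory was developed in \cite{AS13,ALW14,LL15}. Andrews--Li--Wei \cite{ALW14} treated shrinkers with parallel principal normal, and Arezzo--Sun \cite{AS13} treated those with flat normal bundle, nowhere vanishing mean curvature, and bounded geometry. Very recently, T.-K. Lee and Y.-I. Lee \cite{LL26} showed that the plane is the only oriented $F$-stable \emph{Lagrangian} shrinker in $\R^4$. For general closed $F$-stable surfaces, Colding--Minicozzi \cite{CM20} bounded the entropy and the codimension in terms of the genus.

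Our classification leads to a sharp geometric inequality.

\begin{thm}
\label{thm:entropy-bound}
Every closed orientable immersed surface $M$ in $\R^4$ satisfies
\[
\lambda(M)\ge\lambda(\Sp^2)=\frac4e,
\]
with equality if and only if $M$ is a round sphere.
\end{thm}

For hypersurfaces, this inequality is due to Colding--Ilmanen--Minicozzi--White \cite{CIMW13} in the case of shrinkers, and to Bernstein--Wang \cite{BW16} and Zhu \cite{Z20} in general. Colding--Minicozzi \cite{CM20} conjectured that it holds for closed two-dimensional shrinkers of any codimension. This is known for shrinkers diffeomorphic to $\mathbb{RP}^2$ by Bernstein \cite{B25} and to $\Sp^2$ by S. Wang \cite{W26}. Theorem~\ref{thm:entropy-bound} proves the conjecture in $\R^4$ for orientable surfaces of every genus, and it does not require the surface to be a shrinker.

The proof runs as follows. In codimension one, stability forces the mean curvature to be a first eigenfunction of a scalar operator, so that it has a sign. This argument has no counterpart for systems. We replace it by a study of the operator
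\[
\cD=\sum_i c(e_i)\bd_i+\frac12\iota_x
\]
on functions from $\Sigma$ to the exterior algebra of $\R^{n+2}$, where $c$ is Clifford multiplication. The shrinker equation makes $\cD$ symmetric for the Gaussian measure. In Section~\ref{sec:dirac}, we show that $\cD$ has index zero as a map from even forms to odd forms. It annihilates the constant $1$, so it also annihilates a nonzero odd form $\eta$. Moreover, $\cD^2=\cT+\frac12\cN$, where $\cN\ge0$ counts the tangential degree of a form.

In Section~\ref{sec:index-form}, we show that in codimension two, $\cT$ is a trace of the stability operator, shifted so that translations lie in its kernel. An orientation supplies additional solutions of $\cT\psi=0$, and there are exactly enough of them to absorb the instability coming from dilation. Hence stability implies $\cT\ge0$. In Section~\ref{sec:classification}, we deduce that $\eta$ is a parallel normal field and that $\Sigma$ lies in a hyperplane. Section~\ref{sec:entropy} contains the results on entropy and some remarks.

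Several ingredients have a history. Rotating the translation fields in the normal bundle and summing over a basis is Micallef's idea for stable minimal surfaces in $\R^4$ \cite{M84}. The operator $\cD$ is a submanifold Dirac operator (see \cite{Ba98}) with a potential of the kind used by Callias \cite{C78} and Witten \cite{Wi82}. Bounding Dirac eigenvalues from above by an index argument goes back to Vafa--Witten \cite{VW84}, and Stryker \cite{S26} recently applied index theory to stable minimal surfaces in $\R^3$. Once $\Sigma$ is known to be a hypersurface, we follow \cite{H90,CM12}. The deductions of Theorems~\ref{thm:entropy-stable} and~\ref{thm:entropy-bound} adapt the strategies of \cite{CM12} and of \cite{CIMW13,BW16}, respectively.

\section{\bf Preliminaries}
\label{sec:prelim}

\subsection{Shrinkers}
Let $x\colon\Sigma^n\to\R^{n+2}$ be a shrinker. For a complete shrinker, properness is equivalent to Euclidean volume growth \cite{DX13,CZ13}. Thus polynomials are integrable for the Gaussian measure
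\[
d\mu=(4\pi)^{-n/2}e^{-|x|^2/4}\,d\mathrm{vol}.
\]
We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\mu)$. We fix radial cut-off functions $0\le\chi_R\le1$ with $\chi_R=1$ for $|x|\le R$, $\chi_R=0$ for $|x|\ge2R$, and $|\n\chi_R|\le 2/R$. They have compact support on $\Sigma$.

Let $e_1,\dots,e_n$ be a local orthonormal tangent frame, $A_{ij}=A(e_i,e_j)$ the second fundamental form, and $\h=\sum_iA_{ii}$. We write $\bd_i$ for the derivative along $e_i$ of a function with values in a fixed vector space. The drift Laplacian $\cL=\Delta-\frac12\n_{x^\top}$ acts componentwise on such functions, and $\cL^\perp$ is the corresponding operator for the normal connection. On normal fields, define
\[
SV=\sum_{i,j}\pair{A_{ij},V}A_{ij}\qquad\text{and}\qquad P=-\cL^\perp-S.
\]

\begin{lemma}
For any smooth map $y\colon\Sigma\to\R^{n+2}$,
\begin{equation}\label{eq:P-ambient}
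P(y^\perp)=-(\cL y)^\perp+2\sum_{i,j}\pair{\bd_jy,e_i}A_{ij}.
\end{equation}
In particular, $Pa^\perp=0$ for every constant vector $a$, and $P\h=-\frac12\h$.
\end{lemma}

\begin{proof}
Differentiating $a^\perp$ and the shrinker equation gives
\begin{equation}\label{eq:first-derivatives}
\n_j^\perp a^\perp=-A(e_j,a^\top)\qquad\text{and}\qquad \n_j^\perp\h=\tfrac12A(e_j,x^\top).
\end{equation}
By the Codazzi equation, $\Delta^\perp a^\perp=-\n^\perp_{a^\top}\h-Sa^\perp=\frac12\n^\perp_{x^\top}a^\perp-Sa^\perp$. Hence $Pa^\perp=0$. Expanding $y$ in a constant basis and using the product rule gives \eqref{eq:P-ambient}. For the last claim, take $y=x$ and use $\cL x=-x/2$.
\end{proof}

We use two standard facts. If $\h\equiv0$, then $\Sigma$ is a smooth cone and hence a plane. If $a^\perp\equiv0$ for all $a$ in a subspace $Z$, then $\Sigma=\Sigma'\times Z$ for a shrinker $\Sigma'$ in $Z^\perp$.

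\subsection{$F$-stability}
The $F$-functionals and the entropy of an $n$-dimensional submanifold $M$ are
\[
F_{x_0,t_0}(M)=(4\pi t_0)^{-n/2}\int_Me^{-|x-x_0|^2/(4t_0)}\,d\mathrm{vol},
\qquad \lambda(M)=\sup_{x_0,\,t_0>0}F_{x_0,t_0}(M).
\]

\begin{definition}
A shrinker $\Sigma$ is {\bf $F$-stable} if each compactly supported variation $\Sigma_s$ can be accompanied by paths $x_s$ through $0$ and $t_s$ through $1$ for which $\bd_s^2F_{x_s,t_s}(\Sigma_s)|_{s=0}\ge0$.
\end{definition}

For a compactly supported normal field $V$, set
\[
B(V)=(PV,V)=\int_\Sigma\left(|\n^\perp V|^2-\pair{SV,V}\right)d\mu.
\]
The usual index form is $Q(V)=B(V)-\frac12\|V\|^2$. Suppose $\Sigma_s$, $x_s$, and $t_s$ have initial velocities $V$, $y$, and $\tau$. The first variation of $F_{x_s,t_s}(\Sigma_s)$ vanishes, and the second variation formula of \cite{CM12,AS13,ALW14,LL15} can be written as
\begin{equation}\label{eq:second-variation}
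\bd_s^2F_{x_s,t_s}(\Sigma_s)|_{s=0}=B(V)-2\tau(V,\h)-\tau^2\|\h\|^2-\tfrac12\|V-y^\perp\|^2.
\end{equation}
Consequently, every $F$-stable shrinker satisfies
\begin{equation}\label{eq:star}
B(V)\ge0\quad\text{for all compactly supported normal fields $V$ with }(V,\h)=0.\tag{$\star$}
\end{equation}
We will classify the orientable shrinkers satisfying this weaker condition.

\subsection{Test fields without compact support}
Since we assume no curvature bounds, we record how \eqref{eq:star} applies to bounded fields. Integration by parts shows that, for any smooth normal field $W$,
\begin{equation}\label{eq:cutoff}
B(\chi_RW)=\int_\Sigma\left(\chi_R^2\pair{PW,W}+|\n\chi_R|^2|W|^2\right)d\mu.
\end{equation}

\begin{lemma}
\label{lem:test}
Suppose \eqref{eq:star} holds and $\h\not\equiv0$. If $W_1,\dots,W_m$ are bounded smooth normal fields with $(W_j,\h)=0$, then
\[
\liminf_{R\to\infty}\int_\Sigma\chi_R^2\sum_j\pair{PW_j,W_j}\,d\mu\ge0.
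\]
\end{lemma}

\begin{proof}
It suffices to treat a single field $W$. Fix a compactly supported $U$ with $(U,\h)=1$, and let $\varepsilon_R=(\chi_RW,\h)$, which tends to $0$. For large $R$, \eqref{eq:star} gives
\[
0\le B(\chi_RW-\varepsilon_RU)=B(\chi_RW)-2\varepsilon_R(W,PU)+\varepsilon_R^2B(U).
\]
Now apply \eqref{eq:cutoff} and let $R\to\infty$.
\end{proof}

\section{\bf A Dirac operator on shrinkers}
\label{sec:dirac}

This section uses neither stability nor orientability. Let $\Lambda=\Lambda^{\rm ev}\oplus\Lambda^{\rm odd}$ be the exterior algebra of $\R^{n+2}$ with its standard inner product. For $a\in\R^{n+2}$, let $\iota_a$ be contraction with $a$, and define
\[
c(a)\psi=a\wedge\psi-\iota_a\psi\qquad\text{and}\qquad\hat c(a)\psi=a\wedge\psi+\iota_a\psi.
\]
Both operators exchange $\Lambda^{\rm ev}$ and $\Lambda^{\rm odd}$. The first is skew-symmetric and the second is symmetric. Writing $\{\cdot,\cdot\}$ for the anticommutator, we have
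\begin{equation}\label{eq:clifford}
\{c(a),c(b)\}=-2\pair{a,b},\qquad\{\hat c(a),\hat c(b)\}=2\pair{a,b},\qquad\{c(a),\hat c(b)\}=0.
\end{equation}

\subsection{The operator and its square}
On functions $\psi\colon\Sigma\to\Lambda$, consider
\begin{align*}
\cD_0&=\sum_ic(e_i)\bd_i-\tfrac14c(x), &
\cD&=\cD_0+\tfrac14\hat c(x)=\sum_ic(e_i)\bd_i+\tfrac12\iota_x,\\
\cT&=-\cL+\sum_{i,j}c(e_i)c(A_{ij})\bd_j, &
\cN&=\sum_ie_i\wedge\iota_{e_i}.
\end{align*}
The endomorphism $\cN$ is symmetric, and $\pair{\cN\psi,\psi}=\sum_i|\iota_{e_i}\psi|^2$.

\begin{lemma}
\label{lem:square}
The operators $\cD_0$, $\cD$, and $\cT$ are formally symmetric in $L^2(\mu)$, and
\begin{equation}\label{eq:square}
\cD^2=\cT+\tfrac12\cN.
\end{equation}
\end{lemma}

\begin{proof}
Write $D=\sum_ic(e_i)\bd_i$. We compute at a point where $\n_ie_j=0$, so that $\bd_ie_j=A_{ij}$. The tangent field $Y=\sum_i\pair{c(e_i)\psi,\phi}e_i$ satisfies
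\[
\operatorname{div}Y=\pair{D\psi,\phi}-\pair{\psi,D\phi}+\pair{c(\h)\psi,\phi}.
\]
If $\psi$ or $\phi$ has compact support, then $\int\operatorname{div}Y\,d\mu=\frac12(c(x^\top)\psi,\phi)$. Since $\frac12x^\top-\h=\frac12x$, we obtain
\[
(D\psi,\phi)-(\psi,D\phi)=\tfrac12(c(x)\psi,\phi).
\]
This says that $\cD_0$ is symmetric, and hence so is $\cD$. Next, \eqref{eq:clifford} and the identities $c(e_i)\iota_{e_i}=e_i\wedge\iota_{e_i}$ and $\{c(e_i),\iota_x\}=\pair{x,e_i}$ give
\[
D^2=-\Delta+\sum_{i,j}c(e_i)c(A_{ij})\bd_j\qquad\text{and}\qquad\{D,\iota_x\}=\cN+\bd_{x^\top}.
\]
Together with $\iota_x^2=0$, these prove \eqref{eq:square}. The symmetry of $\cT$ follows.
\end{proof}

\subsection{An odd solution}

\begin{prop}
\label{prop:odd}
There is a smooth $\eta\colon\Sigma\to\Lambda^{\rm odd}$ with $0<\|\eta\|<\infty$ and $\cD\eta=0$.
\end{prop}

\begin{proof}
For $s>0$ and $p\in\R^{n+2}$, consider the symmetric elliptic operator
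\[
\cD_{s,p}=\cD_0+s\,\hat c(x-p),
\]
so that $\cD=\cD_{1/4,0}$. By \eqref{eq:clifford}, $\{\cD_0,\hat c(x-p)\}=\sum_ic(e_i)\hat c(e_i)$, which has pointwise norm at most $n$. Thus, for compactly supported $\psi$,
\begin{equation}\label{eq:coercive}
\|\cD_{s,p}\psi\|^2\ge\|\cD_0\psi\|^2+s^2\big\||x-p|\psi\big\|^2-ns\|\psi\|^2.
\end{equation}
Let $X=X^{\rm ev}\oplus X^{\rm odd}\subset L^2(\mu)$ be the completion of $C_c^\infty(\Sigma;\Lambda)$ in the norm
\[
\|\psi\|_X^2=\|\psi\|^2+\|\cD_0\psi\|^2+\big\||x|\psi\big\|^2.
\]
The operators $\cD_{s,p}\colon X\to L^2(\mu)$ are bounded and depend continuously on $(s,p)$ in the operator norm. By \eqref{eq:coercive},
\begin{equation}\label{eq:graph-norm}
\|\psi\|_X\le C(s,p)\left(\|\cD_{s,p}\psi\|+\|\psi\|\right).
\end{equation}
The inclusion $X\subset L^2(\mu)$ is compact. Indeed, the sets $\{|x|\le R\}$ are compact by properness, so the interior elliptic estimate and Rellich's theorem apply on them, while $\int_{|x|>R}|\psi|^2d\mu\le R^{-2}\|\psi\|_X^2$. Hence $\cD_{s,p}$ has finite-dimensional kernel and closed range.

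Suppose $\psi\in L^2(\mu)$ solves $\cD_{s,p}\psi=0$ weakly. Then $\psi$ is smooth, and $\cD_{s,p}(\chi_R\psi)=c(\n\chi_R)\psi\to0$ in $L^2(\mu)$. By \eqref{eq:graph-norm}, $\chi_R\psi$ is Cauchy in $X$, so $\psi\in X$. It follows that $\cD_{s,p}\colon X^{\rm ev}\to L^2(\mu;\Lambda^{\rm odd})$ is Fredholm, with index
\[
\dim\ker(\cD_{s,p}|_{X^{\rm ev}})-\dim\ker(\cD_{s,p}|_{X^{\rm odd}}).
\]
By continuity, this number does not depend on $(s,p)$.

The image of $\Sigma$ is closed and has measure zero, so some point $p$ is at distance $d>0$ from it. If $sd^2>n$, then \eqref{eq:coercive} shows that $\cD_{s,p}$ has no kernel. The index is therefore zero. Finally, the constant function $1\in\Lambda^0$ belongs to $L^2(\mu)$ and satisfies $\cD1=0$. Thus the even kernel of $\cD$ is nontrivial, and so is the odd kernel.
\end{proof}

\section{\bf Calculating the index form}
\label{sec:index-form}

From now on, $\Sigma$ is orientable. Its normal bundle is then an oriented plane bundle, and we let $J$ be the rotation by $\pi/2$ in it. We use local orthonormal normal frames $\nu_1,\nu_2=J\nu_1$. The rotation $J$ is parallel, and it anticommutes with the trace-free part $S^\circ$ of $S$. Therefore,
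\begin{equation}\label{eq:PJ}
PJ=J(P+2S^\circ).
\end{equation}

\subsection{A trace formula}
Let $\sigma$ run over an orthonormal basis of $\Lambda$. To a function $\psi\colon\Sigma\to\Lambda$ we associate the normal fields
\[
V_\sigma(\psi)=\sum_{\alpha=1}^2\pair{c(\nu_\alpha)\psi,\sigma}\,\nu_\alpha.
\]
We also set $\Gamma=c(\nu_1)c(\nu_2)$. At each point, this is an isometry of $\Lambda$ that does not depend on the choice of oriented frame.

\begin{lemma}
\label{lem:trace}
For smooth $\psi,\phi\colon\Sigma\to\Lambda$, we have pointwise
\begin{equation}\label{eq:trace}
\sum_\sigma\pair{PV_\sigma(\psi),V_\sigma(\phi)}=2\pair{\cT\psi,\phi}.
\end{equation}
Moreover, $\cT(\Gamma\omega)=0$ for every constant $\omega\in\Lambda$.
\end{lemma}

\begin{proof}
Define the linear map $y_\sigma\colon\Lambda\to\R^{n+2}$ by $\pair{y_\sigma(\psi),a}=\pair{c(a)\psi,\sigma}$. Then $V_\sigma(\psi)=y_\sigma(\psi)^\perp$ and
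\[
\sum_\sigma\pair{y_\sigma(\psi),a}\pair{y_\sigma(\phi),b}=\pair{c(a)\psi,c(b)\phi}.
\]
Since $y_\sigma$ has constant coefficients, \eqref{eq:P-ambient} gives
\begin{align*}
\sum_\sigma\pair{PV_\sigma(\psi),V_\sigma(\phi)}
&=-\sum_{\alpha=1}^2\pair{c(\nu_\alpha)\cL\psi,c(\nu_\alpha)\phi}+2\sum_{i,j}\pair{c(e_i)\bd_j\psi,c(A_{ij})\phi}\\
&=-2\pair{\cL\psi,\phi}+2\sum_{i,j}\pair{c(e_i)c(A_{ij})\bd_j\psi,\phi}.
\end{align*}
In the last step, we used that $c(A_{ij})$ is skew-symmetric and anticommutes with $c(e_i)$. This proves \eqref{eq:trace}.

By \eqref{eq:clifford}, every normal vector $\nu$ satisfies
\begin{equation}\label{eq:Gamma}
c(\nu)\Gamma=-c(J\nu),
\end{equation}
and so $V_\sigma(\Gamma\psi)=JV_\sigma(\psi)$. Since $S^\circ$ is symmetric and trace-free,
\[
\sum_\sigma\pair{S^\circ V_\sigma(\psi),V_\sigma(\phi)}=\sum_{\alpha,\beta}S^\circ_{\alpha\beta}\pair{c(\nu_\alpha)\psi,c(\nu_\beta)\phi}=(\operatorname{tr}S^\circ)\pair{\psi,\phi}=0.
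\]
Now \eqref{eq:PJ} and \eqref{eq:trace} yield $\pair{\cT\Gamma\psi,\Gamma\phi}=\pair{\cT\psi,\phi}$. Thus $\cT$ commutes with $\Gamma$. As $\cT$ annihilates constants, the second claim follows.
\end{proof}

\subsection{Non-negativity of $\cT$}
To apply \eqref{eq:star} to all the fields $V_\sigma(\psi)$, we must impose $\dim\Lambda$ linear conditions on $\psi$. The solutions $\Gamma\omega$ provide the same number of free parameters. The next lemma shows that the resulting linear system is invertible.

\begin{lemma}
\label{lem:v}
If \eqref{eq:star} holds and $\h\not\equiv0$, then the vector $v=\int_\Sigma J\h\,d\mu\in\R^{n+2}$ is nonzero.
\end{lemma}

\begin{proof}
By \eqref{eq:cutoff} and $P\h=-\frac12\h$, we can fix $\zeta=\chi_{R_0}$ with $B(\zeta\h)<0$. Let $E_1,\dots,E_{n+2}$ be the standard basis of $\R^{n+2}$, and put
\[
W_a=JE_a^\perp\qquad\text{and}\qquad U_a=\zeta^2\pair{\h,E_a}J\h.
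\]
By \eqref{eq:PJ}, $PW_a=2JS^\circ E_a^\perp$. Hence
\[
\sum_a\pair{PW_a,W_a}=2\operatorname{tr}S^\circ=0\qquad\text{and}\qquad\sum_a\pair{PW_a,U_a}=2\zeta^2\pair{S^\circ\h,\h}.
\]
Suppose $v=0$. Then $(W_a,\h)=-\pair{v,E_a}=0$, and $U_a$ is pointwise orthogonal to $\h$. Lemma~\ref{lem:test}, applied to the fields $W_a+tU_a$, gives
\[
4t\int_\Sigma\zeta^2\pair{S^\circ\h,\h}\,d\mu+t^2\sum_aB(U_a)\ge0\qquad\text{for all }t\in\R.
\]
The integral must therefore vanish. Then \eqref{eq:PJ} implies $B(\zeta J\h)=B(\zeta\h)<0$. This contradicts \eqref{eq:star}, because $\zeta J\h$ is orthogonal to $\h$.
\end{proof}

\begin{prop}
\label{prop:T-positive}
If \eqref{eq:star} holds and $\h\not\equiv0$, then $(\cT\psi,\psi)\ge0$ for all $\psi\in C_c^\infty(\Sigma;\Lambda)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:v} and $c(v)^2=-|v|^2$, there is $\omega\in\Lambda$ with $c(v)\omega=\int_\Sigma c(\h)\psi\,d\mu$. Let $\phi=\psi+\Gamma\omega$. The fields $V_\sigma(\phi)$ are bounded, and \eqref{eq:Gamma} gives
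\[
(V_\sigma(\phi),\h)=\Big\langle\int_\Sigma c(\h)\psi\,d\mu-c(v)\omega,\ \sigma\Big\rangle=0
\]
for every $\sigma$. By Lemma~\ref{lem:trace}, $\cT\phi=\cT\psi$, which has compact support. Lemma~\ref{lem:test}, the trace formula \eqref{eq:trace}, and the symmetry of $\cT$ now imply
\[
0\le(\cT\phi,\phi)=(\cT\psi,\psi)+(\psi,\cT(\Gamma\omega))=(\cT\psi,\psi).\qedhere
\]
\end{proof}

\section{\bf Classification of stable shrinkers}
\label{sec:classification}

In this section, we prove the following statement, from which Theorems~\ref{thm:main} and~\ref{thm:entropy-stable} both follow.

\begin{thm}
\label{thm:star}
An orientable shrinker $\Sigma^n$ in $\R^{n+2}$ satisfying \eqref{eq:star} is a generalized cylinder.
\end{thm}

We may assume $\h\not\equiv0$, since otherwise $\Sigma$ is a plane.

\subsection{Reduction of the codimension}

\begin{prop}
\label{prop:hyperplane}
If \eqref{eq:star} holds and $\h\not\equiv0$, then $\Sigma$ lies in a hyperplane through the origin.
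\end{prop}

\begin{proof}
Let $\eta$ be given by Proposition~\ref{prop:odd}. By \eqref{eq:square} and Proposition~\ref{prop:T-positive},
\[
\frac12\int_\Sigma\chi_R^2\sum_i|\iota_{e_i}\eta|^2\,d\mu\le\|\cD(\chi_R\eta)\|^2=\int_\Sigma|\n\chi_R|^2|\eta|^2\,d\mu\longrightarrow0.
\]
Thus $\iota_{e_i}\eta=0$ for all $i$, which means that $\eta$ takes values in the exterior algebra of the normal plane. Since $\eta$ is odd, it is a normal vector field. Using $\bd_i\eta=\n_i^\perp\eta-\sum_j\pair{A_{ij},\eta}e_j$ and the shrinker equation, we find
\[
0=\cD\eta=\sum_ie_i\wedge\n_i^\perp\eta+\pair{\h,\eta}+\tfrac12\pair{x,\eta}=\sum_ie_i\wedge\n_i^\perp\eta.
\]
Hence $\eta$ is parallel, and so is $J\eta$.

The two-dimensional space spanned by $\eta$ and $J\eta$ contains a parallel unit field $\nu$ with $(\nu,\h)=0$. Since $\pair{P\nu,\nu}=-\sum_{i,j}\pair{A_{ij},\nu}^2$, Lemma~\ref{lem:test} forces $\pair{A,\nu}\equiv0$. Therefore $\nu$ is a constant vector, and $\pair{x,\nu}=-2\pair{\h,\nu}=0$.
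\end{proof}

\subsection{Hypersurfaces}
What remains is the argument of Huisken and Colding--Minicozzi. We include it because our shrinkers are only immersed.

\begin{proof}[Proof of Theorem~\ref{thm:star}]
By Proposition~\ref{prop:hyperplane}, $\Sigma$ is a hypersurface of $\R^{n+1}$ with unit normal $\N=J\nu$. Write $\h=h\N$ and $A=\mathrm{II}\,\N$. The equation $P\h=-\frac12\h$ and Simons' identity for shrinking hypersurfaces \cite[Section~10]{CM12} read
\begin{equation}\label{eq:simons}
(\cL+|A|^2)h=\tfrac12h\qquad\text{and}\qquad(\cL+|A|^2)\mathrm{II}=\tfrac12\mathrm{II}.
\end{equation}
By \eqref{eq:star} and approximation, $B$ is not negative definite on any two-dimensional space of compactly supported Lipschitz fields. If $h$ changed sign, its positive and negative parts $h_\pm$ would give such a space, since
\[
B(\chi_Rh_\pm\N)=\int_\Sigma\left(|\n\chi_R|^2-\tfrac12\chi_R^2\right)h_\pm^2\,d\mu<0
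\]
for large $R$. By the strong maximum principle, we may thus assume $h>0$.

Multiplying $\cL\log h=\frac12-|A|^2-|\n\log h|^2$ by $\chi_R^2$ and integrating gives
\[
\int_\Sigma\chi_R^2|A|^2\,d\mu\le\int_\Sigma\left(|\n\chi_R|^2+\tfrac12\chi_R^2\right)d\mu,
\]
so $|A|\in L^2(\mu)$. By \eqref{eq:simons}, the tensor $b=\mathrm{II}/h$ satisfies $\operatorname{div}(e^{-|x|^2/4}h^2\n b)=0$. Testing this equation with $\chi_R^2b$ yields
\[
\int_\Sigma\chi_R^2h^2|\n b|^2\,d\mu\le4\int_\Sigma|\n\chi_R|^2|A|^2\,d\mu\longrightarrow0.
\]
Thus $b$ is parallel. Its kernel is a parallel distribution annihilated by $A$, so it is a constant subspace of $\R^{n+1}$. Hence $\Sigma=\Sigma'\times\R^{n-k}$ with $k\ge1$ and $b$ invertible on $\Sigma'$.

Suppose $k\ge2$. The Codazzi equation becomes $b_{j\ell}\n_ih=b_{i\ell}\n_jh$. Taking $j=\ell\ne i$ in an eigenbasis of $b$ on $\Sigma'$ gives $\n h=0$. Then \eqref{eq:first-derivatives} implies $x^\top=0$ on $\Sigma'$. So $\Sigma'$ covers a round sphere centered at the origin, and it equals $\Sp^k(\sqrt{2k})$ because the sphere is simply connected.

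Suppose $k=1$. By \eqref{eq:first-derivatives}, $h=Ce^{|x|^2/4}$ on $\Sigma'$ for some $C>0$. Since $h\le|x|/2$, the curve $\Sigma'$ is bounded, and it is closed by properness. It is locally convex, say with turning number $m\ge1$. For a unit vector $a$ in its plane, $a^\perp$ solves $Pa^\perp=0$ and has $2m$ nodal intervals. If $m\ge2$, we enlarge two non-adjacent nodal intervals slightly to get disjoint arcs, on each of which $P$ has a negative first Dirichlet eigenvalue. Extend the two eigenfunctions by zero to $\Sigma'$, then constantly along $\R^{n-1}$, and cut them off. This gives a two-dimensional space on which $B$ is negative definite, a contradiction. Hence $m=1$ and $\Sigma'$ is embedded. The only embedded closed shrinking curve in the plane is the round circle \cite{AL86}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An $F$-stable shrinker satisfies \eqref{eq:star}, so it is some $\Sp^k(\sqrt{2k})\times\R^{n-k}$ by Theorem~\ref{thm:star}. Suppose $0<k<n$, and let $z$ be a coordinate on $\R^{n-k}$. Then $P(z\N)=0$, so $V=\chi_Rz\N$ has $Q(V)<0$ for large $R$. Being odd in $z$, this field is orthogonal to $\h$ and to every $y^\perp$. Thus \eqref{eq:second-variation} is at most $Q(V)$ for all $y$ and $\tau$, and $\Sigma$ is not $F$-stable.

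The converse is known (cf. \cite{ALW14,LL15}), and we recall the reason. On the sphere, $-\cL$ has eigenvalue $0$ on constants and $\frac12$ on linear functions, and all its other eigenvalues exceed $1$. The operator of $Q$ is $-\cL-1$ in the direction $\N$ and $-\cL-\frac12$ in the direction $\nu$. On the plane, it is $-\cL-\frac12$ in both normal directions, and the first nonzero eigenvalue of $-\cL$ is $\frac12$. In both cases, any $V$ has a spectral decomposition $V=t\h+a^\perp+V'$ with $Q(V')\ge0$. For $\tau=-t$ and $y=a$, the right-hand side of \eqref{eq:second-variation} equals $Q(V')$.
\end{proof}

\section{\bf Entropy}
\label{sec:entropy}

\subsection{Lowering the entropy}

\begin{proof}[Proof of Theorem~\ref{thm:entropy-stable}]
Euclidean factors do not change the entropy, and $\Sigma'$ is again orientable and of codimension two. We may therefore assume $m=0$. Then $\h\not\equiv0$, and $y^\perp\not\equiv0$ for every $y\ne0$. By Theorem~\ref{thm:star}, there is a compactly supported $V$ with $(V,\h)=0$ and $B(V)<0$. Let $\Sigma_s$ be the immersion $x+sV$, and let $G(s,x_0,t_0)=F_{x_0,t_0}(\Sigma_s)$.

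The point $(0,0,1)$ is critical for $G$. By \eqref{eq:second-variation}, the Hessian there in the direction $(r,y,\tau)$ is
\[
r^2B(V)-\tau^2\|\h\|^2-\tfrac12\|rV-y^\perp\|^2,
\]
which is negative definite. Put $G_0=G(0,0,1)$. There are $\varepsilon>0$ and a ball $U$ about $(0,1)$ such that $G<G_0$ on $[-\varepsilon,\varepsilon]\times\overline U$, except at $(0,0,1)$.

Apply Huisken's monotonicity formula \cite{H90} to the flow $\sqrt{-t}\,\Sigma$, centered at a spacetime point $(y,\tau)$. With $\rho=(-t)^{-1/2}$, it says that $G(0,\rho y,1+\tau\rho^2)$ is non-increasing in $\rho>0$ as long as $1+\tau\rho^2>0$. Every $(x_0,t_0)\notin U$ is joined to $(0,1)$ by such a path, and the path meets $\bd U$. Hence $\lambda(\Sigma)=G_0$, and for some $\delta>0$,
\begin{equation}\label{eq:gap}
G(0,x_0,t_0)\le G_0-2\delta\qquad\text{for all }(x_0,t_0)\notin U.
\end{equation}

It remains to show that $G(s,\cdot,\cdot)\le G_0-\delta$ outside $U$ for small $s$. Otherwise, there are $s_j\to0$ and $(x_j,t_j)\notin U$ with $G(s_j,x_j,t_j)>G_0-\delta$. Since $V$ has compact support, $G(s_j,x_j,t_j)-G(0,x_j,t_j)$ tends to zero along any subsequence on which $t_j$ is bounded away from zero or $|x_j|\to\infty$. By \eqref{eq:gap}, we may thus assume $t_j\to0$ and $x_j\to p$. Near $p$, the immersion $\Sigma$ consists of finitely many sheets through $p$, say $q$ of them. Each corresponding sheet of $\Sigma_{s_j}$ contributes at most $1+o(1)$ to $G(s_j,x_j,t_j)$, and the rest contributes $o(1)$ by the volume growth. Therefore,
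\[
G_0-\delta\le q=\lim_{t\to0}G(0,p,t)\le G_0-2\delta,
\]
a contradiction.
\end{proof}

\subsection{Closed surfaces in $\R^4$}
We work with two-dimensional integral Brakke flows $\{\mu_t\}$ in $\R^4$. Such a flow is \emph{unit regular} if it is smooth in a spacetime neighborhood of each point of Gaussian density one. We call it \emph{oriented} if, for almost every $t$, its varifold is the sum of the varifold of an integral cycle and twice an integral varifold. We call it \emph{admissible} if it is unit regular, oriented, and has entropy at most $4/e$. We need two known facts.

\begin{enumerate}
\item \emph{Compactness.} A sequence of admissible flows subconverges to an admissible flow. The limit exists by \cite[Section~7]{I94}, is unit regular by \cite[Theorem~4.2]{SW20}, and is oriented by \cite[Theorem~1.2 and Section~4]{W09}.
\item \emph{Existence.} A closed embedded oriented surface $M$ with $\lambda(M)\le4/e$ is the initial condition of a flow that is admissible for $t>0$, has entropy at most $\lambda(M)$, and is nonzero for small $t>0$. This is the flow given by elliptic regularization; see \cite[Section~8]{I94} and \cite[Section~4]{W09}. The approximating translators are unit regular by Allard's theorem, and so the limit is unit regular by \cite{SW20}.
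\end{enumerate}

An admissible flow defined for all $t\in\R$ will be called \emph{terminal} if it is nonzero and shrinks self-similarly about the origin for $t<0$, and it vanishes for $t>0$.

\begin{lemma}
\label{lem:terminal}
For $t<0$, a terminal flow is $\sqrt{-t}\,\Sigma$ with multiplicity one, where $\Sigma$ is a closed embedded orientable shrinker.
\end{lemma}

\begin{proof}
The time $-1$ slice is an integral varifold with $\h=-x^\perp/2$. Its tangent cones are stationary and have density at most $4/e<3/2$ everywhere. Their links are geodesic networks \cite{AA76}, and a junction would have density at least $3/2$. Hence each link is a single great circle. By Allard's theorem, the slice is a smooth properly embedded surface $\Sigma$ of multiplicity one. It carries a cycle of multiplicity one, so it is orientable by the constancy theorem. It is connected because each component has Gaussian area at least $1$.

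Suppose there are $x_j\in\Sigma$ with $|x_j|\to\infty$ and $x_j/|x_j|\to p$. The points $(x_j/|x_j|,-|x_j|^{-2})$ lie on the flow, so the Gaussian density at $(p,0)$ is at least one. A tangent flow at $(p,0)$ is then terminal, and it splits off the line $\R p$ by the self-similarity of the original flow (see \cite{W97}). By the first paragraph, its time $-1$ slice is $\gamma\times\R$ for a properly embedded shrinking curve $\gamma$ in $\R^3$. The equation $\gamma''=-\gamma^\perp/2$ keeps $\gamma$ in a plane, so $\gamma$ is a line or a round circle \cite{AL86}. The circle has entropy $\sqrt{2\pi/e}>4/e$. The line gives a multiplicity one plane that vanishes at time zero, which is not unit regular. Hence $\Sigma$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy-bound}]
Let $M$ be a closed orientable surface with $\lambda(M)\le4/e$. It is embedded because $\lambda(M)<2$. Its admissible flow vanishes at a time $t_*\in(0,\infty)$, by comparison with a large sphere. The spacetime support is compact, so it contains a point $(p,t_*)$. The Gaussian density there is at least one, and any tangent flow at this point is terminal. By the monotonicity formula, the corresponding shrinker $\Sigma_M$ satisfies
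\begin{equation}\label{eq:extinction}
\lambda(\Sigma_M)=F_{0,1}(\Sigma_M)\le F_{p,t_*}(M)\le\lambda(M).
\end{equation}

The Gaussian area of the time $-1$ slice is at least $1$ for a terminal flow. It is continuous under convergence of admissible flows, since their area ratios are uniformly bounded. Thus limits of terminal flows are terminal, and some terminal flow has least entropy. Let $\Sigma$ be the shrinker of any such minimizer. It is closed by Lemma~\ref{lem:terminal}. If it were not a round sphere, Theorem~\ref{thm:entropy-stable} would give a closed orientable $M'$ with $\lambda(M')<\lambda(\Sigma)$. Then \eqref{eq:extinction} for $M'$ would contradict minimality.

The least entropy of a terminal flow is therefore $4/e$. So every terminal flow is a minimizer, and hence is a shrinking round sphere. It follows from \eqref{eq:extinction} that $\lambda(M)=4/e$ and that equality holds in the monotonicity formula centered at $(p,t_*)$. Thus the flow of $M$ is a shrinking round sphere for $0<t<t_*$. Since $\mu_0\ge\lim_{t\downarrow0}\mu_t$, the surface $M$ contains the limiting sphere. The two have the same value of $F_{p,t_*}$, so they coincide.
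\end{proof}

\subsection{Additional remarks}

\begin{remark}
Orientability enters the proof of Theorem~\ref{thm:main} only through $J$ and $\Gamma$. Proposition~\ref{prop:odd} and the trace formula \eqref{eq:trace} remain valid on the M\"obius shrinker, but the solutions $\Gamma\omega$ are defined there only up to sign. We do not know whether the M\"obius shrinker is the only non-orientable $F$-stable shrinker in $\R^4$. By Theorem~\ref{thm:main}, this is the one remaining case in the classification of smooth $F$-stable shrinking surfaces in $\R^4$.
\end{remark}

\begin{remark}
In codimension $k$, the right-hand side of \eqref{eq:trace} becomes $2\pair{\cT\psi,\phi}-(k-2)\pair{\cL\psi,\phi}$. For $k\ge3$, the new term contributes $(k-2)\|\bd\psi\|^2$ to the quadratic form, and our argument no longer gives $\cT\ge0$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:entropy-stable} perturbs the singularity model. We have not shown that unstable singularities can be avoided by perturbing the initial data. Such a theory in codimension two would also have to deal with branch points and higher multiplicity, which in Theorem~\ref{thm:entropy-bound} are excluded by the entropy bound.
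\end{remark}

\end{document}
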